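\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{blanktheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

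\title[Hodge theory in all degrees on metric manifolds]{Local Dirichlet forms, Hodge theory in all degrees, and the form spectrum of metric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the full $L_2$ de Rham complex of a strongly local Dirichlet form on a closed oriented topological $n$-manifold whose metric is only Ahlfors $n$-regular and linearly locally contractible. Such a space need not have bi-Lipschitz or quasisymmetric charts. We prove that the exterior derivative is closable, that closed forms are locally exact, and that the harmonic $k$-forms represent the $k$-th \v{C}ech cohomology for every $k$. The Hodge Laplacians have discrete spectrum, and their $i$-th positive eigenvalue is comparable to $i^{2/n}$, with constants that depend only on the data. As an application we prove Lott's conjecture that lower bounds for sectional curvature and volume and an upper bound for the diameter give a uniform spectral gap on $k$-forms. Under the same bounds we show that the form spectra of oriented manifolds converge, in all degrees, under Gromov--Hausdorff convergence.

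\tableofcontents
\end{abstract}
\maketitle

\section{Introduction}

This article is about differential forms of arbitrary degree on spaces that carry a strongly local regular Dirichlet form $(\cE,\cF)$ but no coordinates. By a construction of Cipriani and Sauvageot \cite{CS03}, such a form determines a Hilbert space $\cH$ of $1$-forms and a derivation $\partial:\cF\to\cH$. Hinz and Teplyaev \cite{HT15} used it to develop Hodge theory on compact topologically one-dimensional spaces. Under an approximation hypothesis they showed that locally harmonic $1$-forms are dense in the orthogonal complement of the exact ones, and they related this complement to the first \v{C}ech cohomology. Earlier results for finitely ramified fractals can be found in \cite{CGIS,IRT}.

That theory stops in degree one. It has no exterior derivative on $1$-forms, and the obvious candidate can fail to be closable \cite{HT18}. Complexes of higher order forms have since been defined for local Dirichlet spaces \cite{HK24} and for spaces with Ricci curvature bounded below \cite{Gi18}. The question left open is whether, in higher topological dimension and in the absence of charts, the harmonic forms of such a complex compute the topology of the space. We answer it for a large class of spaces of any dimension.

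To describe the results, recall the situation on a closed Riemannian $n$-manifold $M$. The exterior derivative defines a complex of closed operators
\begin{equation}\label{E:complex}
0\to\cH_0\xrightarrow{\partial}\cH_1\xrightarrow{\partial}\cdots\xrightarrow{\partial}\cH_n\to0
\end{equation}
between the spaces of square integrable forms. The Laplacian $\Delta_k=\partial\partial^*+\partial^*\partial$ has discrete spectrum, and its kernel is isomorphic to $\check H^k(M;\R)$. Teleman \cite{Te83} extended this to Lipschitz manifolds. Cheeger \cite{Ch80} treated conical singularities, and Lott \cite{Lo18} treated Alexandrov spaces under a local bi-Lipschitz hypothesis. These theories need local models, because the Poincar\'e lemma is proved by integrating along a contraction, which therefore has to be Lipschitz.

We use no local models. Our space $X$ is a closed oriented topological $n$-manifold with a metric and a measure such that small balls of radius $r$ have measure comparable to $r^n$ and are contractible inside the concentric balls of radius $Ar$. The contractions are merely continuous. The energy measure of a Lipschitz function $f$ is assumed to have a density comparable to $(\Lip f)^2$. Dirichlet forms with this property always exist. See Assumptions \ref{A:space} and \ref{A:form}, in which $A$ is the only constant. The space $\cH_1$ is then the space $\cH$ of \cite{CS03,HT15}, and $\cH_k$ is its $k$-th fiberwise exterior power. Theorem \ref{T:closable} and Corollary \ref{C:core} give the following.

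\begin{blanktheorem}
The rule $\partial(f_0\,\partial f_1\wedge\dots\wedge\partial f_k)=\partial f_0\wedge\dots\wedge\partial f_k$, for Lipschitz functions $f_i$, defines a closable operator from $\cH_k$ to $\cH_{k+1}$. Its closure coincides with the weak exterior derivative.
\end{blanktheorem}

So the complex (\ref{E:complex}) exists on $X$. Our main result, contained in Theorems \ref{T:poincare}, \ref{T:derham} and \ref{T:hodge}, is that it has the classical properties.

\begin{blanktheorem}
A form of positive degree is closed if and only if it is locally exact. For every $k$ there is an orthogonal decomposition
\[\cH_k=\im\partial\oplus\mathbb{H}^k\oplus\im\partial^*,\qquad \mathbb{H}^k:=\ker\Delta_k\cong\check H^k(X;\R).\]
\end{blanktheorem}

The proof is quantitative, and Theorem \ref{T:spectrum} states what it gives for the spectrum.

\begin{blanktheorem}
Each $\Delta_k$ has discrete spectrum. Its $i$-th positive eigenvalue lies between $C^{-1}i^{2/n}$ and $Ci^{2/n}$, where $C$ depends only on $n$ and $A$.
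\end{blanktheorem}

For $k=0$ the lower bound follows from the Poincar\'e inequality of Semmes \cite{Se96a}. For forms of general degree it appears to be new even on smooth manifolds. Colbois and Courtois \cite{CC90} obtained a uniform spectral gap for $k$-forms from bounds on volume and diameter and a two-sided bound on sectional curvature. Lott \cite{Lo04} conjectured that a lower curvature bound suffices. For $1$-forms and a two-sided Ricci bound, spectral convergence was studied by Honda \cite{Ho17}. Theorems \ref{T:lott} and \ref{T:convergence} prove the conjecture and more.

\begin{blanktheorem}
On closed connected Riemannian $n$-manifolds with $\sec\geq-1$, $\vol\geq v$ and $\diam\leq D$, the positive eigenvalues of $\Delta_k$ are bounded below by a positive constant depending only on $n,v,D$. If a sequence of oriented manifolds in this class converges to $X$ in the Gromov--Hausdorff sense, then for every $k$ the eigenvalues of $\Delta_k$ converge to those on $X$.
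\end{blanktheorem}

The idea of the proof is as follows. Continuous contractions cannot be used to integrate forms, but together with Poincar\'e duality they show that certain finite linear systems with integer coefficients are solvable. The volume bounds limit the size of these systems, so there are bounded solutions. In this way we attach to each small $k$-simplex of a nerve a Lipschitz $(n-k)$-form. Pairing with this form replaces integration over the simplex. Whitney interpolation then gives finite rank approximations of the identity, and the homotopies between consecutive scales add up to a parametrix.

The use of quantitative topology to prove analytic inequalities is due to Semmes \cite{Se96a}. Discretization of forms goes back to Weil, Whitney and Dodziuk \cite{We52,Wh57,Do76}, and Mantuano \cite{Ma08} used it for eigenvalue bounds under bounded geometry. Our integral of $n$-forms is a version of the metric fundamental class of Basso, Marti and Wenger \cite{BMW}. We construct it directly because we need its relation to cochains. The passage from cochains to forms is of the kind used in \cite{HK24}. The new ingredients are the dual forms and the parametrix of Section \ref{S:regularization}.

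\begin{remark}
Our assumptions hold for Lipschitz manifolds and for the limit spaces above. They also hold for spaces with wild singularities, such as the self-similar examples of Semmes \cite{Se96b}, which admit no quasisymmetric parametrization. None of the three hypotheses on $X$ can simply be dropped.
\begin{enumerate}
\item[(i)] A compact Heisenberg nilmanifold is linearly locally contractible but has Hausdorff dimension $4$. Its cotangent spaces are two-dimensional, so $\cH_3=0$, while $\check H^3\neq0$.
\item[(ii)] A round $2$-sphere with two points identified is Ahlfors regular and linearly locally contractible but is not a manifold. Points have zero capacity, so there are no nonzero harmonic $1$-forms, while $\check H^1\neq0$.
\item[(iii)] Two spheres joined by a short thin neck satisfy uniform volume bounds but have no uniform spectral gap.
\end{enumerate}
In particular, our results complement those of \cite{HT15}. They say nothing about carpets or other fractals whose Hausdorff dimension exceeds their topological dimension.
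\end{remark}

Section \ref{S:setup} fixes the setting. Section \ref{S:cochains} contains the quantitative topology. In Section \ref{S:derivative} we construct the integral and the exterior derivative, and in Section \ref{S:regularization} the parametrix. The Poincar\'e lemma and the de Rham theorem are proved in Section \ref{S:cech}, and the Hodge theorem and the eigenvalue bounds in Section \ref{S:laplacian}. Section \ref{S:curvature} treats Riemannian manifolds and their limits.

Unless stated otherwise, $C$ denotes a positive constant that depends only on $n$ and $A$ and may change from line to line. Balls are open, and cohomology has real coefficients.

\section{Setup and preliminaries}\label{S:setup}

We begin with the class of spaces and their first order calculus.

\begin{assumption}\label{A:space}
The metric space $(X,d)$ is a closed connected oriented topological manifold of dimension $n\geq2$, and $m$ is a Borel measure on $X$. There is $A\geq2$ such that $\diam X\leq A$ and for all $x\in X$:
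\begin{enumerate}
\item[(a)] $m(B(x,r))\leq Ar^n$ for $r>0$, and $m(B(x,r))\geq A^{-1}r^n$ for $0<r\leq1$;
\item[(b)] for $0<r\leq1$ the ball $B(x,r)$ is contractible inside $B(x,Ar)$.
\end{enumerate}
\end{assumption}

For a Lipschitz function $f$ let $L(f)$ be its Lipschitz constant and
\[\Lip f(x):=\limsup_{x'\to x}\frac{|f(x')-f(x)|}{d(x,x')}.\]
We use three known results. By \cite[Theorem B.10]{Se96a} the space $X$ supports a weak $(1,1)$-Poincar\'e inequality. Therefore, by \cite{Ch99}, $X$ is up to a null set a countable disjoint union of Borel sets $U_\alpha$ of positive measure, with Lipschitz maps $y_\alpha:X\to\R^{k_\alpha}$, such that for every Lipschitz $f$ and a.e. $x\in U_\alpha$ there is a unique linear form $\partial f(x)$ on $\R^{k_\alpha}$ with
\begin{equation}\label{E:diff}
f(x')=f(x)+\partial f(x)\big(y_\alpha(x')-y_\alpha(x)\big)+o(d(x,x')).
\end{equation}
These linear forms make up the cotangent space $T_x^*X$, which has a norm in which $\partial f(x)$ has length $\Lip f(x)$. The map $\partial$ is linear and local and obeys the Leibniz rule. Finally, by \cite{DMR} the image of $m|_{U_\alpha}$ under $y_\alpha$ is absolutely continuous with respect to Lebesgue measure. As $X$ has Hausdorff dimension $n$, it follows that
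\begin{equation}\label{E:rank}
\dim T^*_xX\leq n\quad\text{for a.e. }x.
\end{equation}

\begin{assumption}\label{A:form}
The form $(\cE,\cF)$ is a strongly local regular Dirichlet form on $L_2(X,m)$. The Lipschitz functions form a dense subspace of $\cF$, and their energy measures satisfy
\[A^{-2}(\Lip f)^2\,m\leq\Gamma(f)\leq A^2(\Lip f)^2\,m.\]
\end{assumption}

Such forms exist if $A\geq\sqrt n$. One replaces the norm on each $T_x^*X$ by the inner product of its John ellipsoid and closes $\int|\partial f|^2dm$, see \cite[Section 4]{Ch99}. Conversely, under Assumption \ref{A:form} the densities of the mutual energy measures of the components of $y_\alpha$ define inner products on the spaces $T^*_xX$, and $\Gamma(f)=|\partial f|^2m$. Both assumptions are in force from now on.

\begin{definition}
The \emph{space of $k$-forms} $\cH_k$ is the Hilbert space of square integrable sections of $\Lambda^kT^*X$. The \emph{space of Lipschitz $k$-forms} $\Omega^k$ is the linear span of the forms $f_0\,\partial f_1\wedge\dots\wedge\partial f_k$ with Lipschitz functions $f_i$.
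\end{definition}

The space $\Omega^k$ is dense in $\cH_k$, since the differentials of the maps $y_\alpha$ span the fibers. The map $f\otimes g\mapsto g\,\partial f$ identifies the space $\cH$ of \cite{CS03,HT15} with $\cH_1$. We put $\cH_k=0$ for $k<0$ and $k>n$.

For $0<t\leq1$, a \emph{$t$-net} is a maximal $t$-separated set $N\subset X$. It has at most $Ct^{-n}$ points, and a ball of radius $\Lambda t$ contains at most $C(1+\Lambda)^n$ of them. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The \emph{partition of unity of $N$} is
\begin{equation}\label{E:partition}
\varphi_v:=\frac{\chi(d(v,\cdot)/t)}{\sum_{w\in N}\chi(d(w,\cdot)/t)},\qquad v\in N.
\end{equation}
The function $\varphi_v$ vanishes outside $B(v,2t)$, and $L(\varphi_v)\leq C/t$.

\section{Cochains at a fixed scale}\label{S:cochains}

The aim of this section is Lemma \ref{L:bounded}, which solves cohomological equations with uniform bounds.

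A \emph{$k$-cochain} is a function $c:X^{k+1}\to\R$. Its coboundary is $\delta c(\sigma)=\sum_l(-1)^lc(\sigma^l)$, where $\sigma^l$ is the tuple $\sigma$ without its $l$-th entry. An identity between cochains holds \emph{at scale $t$} if it holds on all tuples of diameter at most $t$. We call $c$ \emph{closed at scale $t$} if $\delta c=0$ at scale $t$. We call it \emph{$t$-supported in $B$} if it vanishes on all tuples of diameter at most $t$ whose first entry is not in $B$. The only $(-1)$-cochain is $0$.

A singular simplex is \emph{$t$-small} if its image has diameter at most $t$. By barycentric subdivision, $t$-small simplices compute the homology of any pair $(X,U)$. A cochain that is closed at scale $t$ defines a cocycle on $t$-small simplices by evaluation on their vertices. In degree $n$ we write $\langle c\rangle$ for the value of this cocycle on the fundamental class $[X]$. This number does not depend on $t$. It vanishes if $c$ is a coboundary at some scale, and it is an integer if $c$ is integer valued.

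For a $k$-cochain $c$ and $k$-tuples $v,w$ put
\[hc(v,w):=\sum_{i=0}^{k-1}(-1)^ic(v_0,\dots,v_i,w_i,\dots,w_{k-1}).\]
For $(k+1)$-tuples $v,w$ we have the usual prism identity
\begin{equation}\label{E:prism}
c(w)-c(v)=h\delta c(v,w)+\sum_l(-1)^lhc(v^l,w^l).
\end{equation}
It shows in particular that $\langle q^*c\rangle=\langle c\rangle$ if the map $q:X\to X$ moves points by at most $\varepsilon$ and $c$ is closed at a scale larger than $2\varepsilon$.

\begin{lemma}\label{L:topology}
There is $\lambda\geq2$, depending only on $n$ and $A$, such that the following holds for $x\in X$ and $0<t\leq r\leq1/\lambda$.
\begin{enumerate}
\item[(i)] Let $0\leq k\leq n$ and let $c$ be a $k$-cochain that is closed at scale $t$ and $t$-supported in $B(x,r)$. If $k=n$, assume $\langle c\rangle=0$. Then $c=\delta b$ at scale $t/\lambda$, where $b$ is $(t/\lambda)$-supported in $B(x,\lambda r)$.
\item[(ii)] There is an integer valued $n$-cochain $c$, closed at scale $t$ and $t$-supported in $B(x,\lambda t)$, with $\langle c\rangle=1$.
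\end{enumerate}
\end{lemma}

\begin{proof}
For a suitable $\lambda_0=\lambda_0(n,A)$ we assign to each tuple $\sigma$ with at most $n+2$ entries and $\diam\sigma\leq1/\lambda_0$ a singular simplex $s(\sigma)$. It has vertices $\sigma$ and diameter at most $\lambda_0\diam\sigma$, and $s$ commutes with taking faces. This is done by induction on the number of entries. The boundary of $s(\sigma)$ is already defined and lies in a ball of radius $C\diam\sigma$, so it can be filled in the ball that is $A$ times as large. The same induction gives homotopies, compatible with faces, from each $(1/\lambda_0)$-small simplex of dimension at most $n$ to the simplex that $s$ assigns to its vertices. Hence replacing the simplices of a small $n$-cycle in this way does not change its homology class. Let $\lambda:=2\lambda_0+2A+2$.

(i) Let $K$ and $K'$ be the closed balls about $x$ of radii $r$ and $2Ar$. By Poincar\'e--Alexander duality \cite[Theorem 6.2.17]{Sp66}, the map
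\[H_k(X,X\setminus K')\to H_k(X,X\setminus K)\]
corresponds to the restriction $\check H^{n-k}(K')\to\check H^{n-k}(K)$. The latter factors through the map induced by the null-homotopic inclusion $B(x,2r)\subset B(x,2Ar)$. So the image is zero for $k<n$, and for $k=n$ it is spanned by the image of $[X]$.

Now $c$ defines a relative cocycle of $(X,X\setminus K)$ on $t$-small simplices. By the above it vanishes on all relative cycles of $(X,X\setminus K')$. Since the coefficients form a field, it is the coboundary of a cochain $b_0$ on $t$-small simplices that vanishes on those in $X\setminus K'$. Put $b:=b_0\circ s$ on tuples of diameter at most $t/\lambda$, and $b:=0$ otherwise. As $s(\sigma)$ has vertices $\sigma$, we get $\delta b=c$ at scale $t/\lambda$. The support property holds because $\lambda r-t>2Ar$.

(ii) Let $u$ be an integral singular $n$-cocycle that vanishes on the simplices avoiding $x$ and takes the value $1$ on $[X]$. Put $c:=u\circ s$ on tuples of diameter at most $t$, and $c:=0$ otherwise.
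\end{proof}

Let $\cC^k$ be the space of $k$-cochains that are finite sums of products $f_0\otimes\dots\otimes f_k$ of Lipschitz functions. The operator $\delta$ maps $\cC^k$ to $\cC^{k+1}$. We use the norms
\[\|c\|_t:=\inf\sum_\beta\prod_{i=0}^k\big(\sup|f_i^\beta|+tL(f_i^\beta)\big),\]
where the infimum is over all representations $c=\sum_\beta f_0^\beta\otimes\dots\otimes f_k^\beta$. These norms are comparable for comparable values of $t$.

\begin{lemma}\label{L:bounded}
For every $\Lambda\geq\lambda$ there is $\Lambda'=\Lambda'(n,A,\Lambda)$ such that the following holds for $x\in X$ and $0<t\leq1/\Lambda'$.
\begin{enumerate}
\item[(i)] If an $n$-cochain $c$ is closed at scale $t$ and $t$-supported in $B(x,\Lambda t)$, then $|\langle c\rangle|\leq\Lambda'\sup|c|$.
\item[(ii)] There is $c\in\cC^n$, closed at scale $t/2$, with $\langle c\rangle=1$, which is a sum of at most $\Lambda'$ products $f_0\otimes\dots\otimes f_n$ of functions that vanish outside $B(x,\Lambda't)$ and satisfy $\sup|f_i|+tL(f_i)\leq\Lambda'$.
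\item[(iii)] Let $0\leq k\leq n$ and let $c\in\cC^k$ be closed at scale $t$ and $t$-supported in $B(x,\Lambda t)$. If $k=n$, assume $\langle c\rangle=0$. Then $c=\delta b$ at scale $t/\Lambda'$, where $b\in\cC^{k-1}$ is $(t/\Lambda')$-supported in $B(x,\Lambda't)$ and $\|b\|_t\leq\Lambda'\|c\|_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof constants may also depend on $\Lambda$. Let $\varepsilon:=t/(10\lambda)$. Choose an $\varepsilon$-net $N$ with partition of unity $(\varphi_v)$ and a nearest point map $q:X\to N$. For a function $c$ on $N^{k+1}$ put
\[Mc:=\sum_{v\in N^{k+1}}c(v)\,\varphi_{v_0}\otimes\dots\otimes\varphi_{v_k}.\]
Then $\delta M=M\delta$. In (\ref{E:prism}) take $w_l=x_l$, choose the $v_l$ independently with probabilities $\varphi_{v_l}(x_l)$, and take expectations. For every cochain $c$ this gives
\begin{equation}\label{E:mollify}
c-Mc=H\delta c+\delta Hc,
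\end{equation}
where
\[Hc(x_0,\dots,x_{k-1})=\sum_{i}(-1)^i\sum_{v_0,\dots,v_i}\varphi_{v_0}(x_0)\cdots\varphi_{v_i}(x_i)\,c(v_0,\dots,v_i,x_i,\dots,x_{k-1}).\]
At scale $\varepsilon$, only values on tuples of diameter at most $5\varepsilon$ enter $M$ and $H$.

Let $Z^k$ be the space of functions on $N^{k+1}$ that vanish on tuples of diameter larger than $t$, are closed at scale $t$, and are $t$-supported in $B(x,\Lambda t)$. Let $Y^k\subset Z^k$ consist of those $c$ for which the system
\begin{equation}\label{E:system}
\delta b'=c\quad\text{on all tuples in $N$ of diameter at most }5\varepsilon
\end{equation}
has a solution $b'$ that vanishes unless its argument has diameter at most $5\varepsilon$ and first entry in $B(x,2\lambda\Lambda t)$. All nontrivial unknowns and equations in these definitions involve only points of $N\cap B(x,3\lambda\Lambda t)$. This set has at most $C$ elements, and the coefficients are bounded integers. So, up to relabeling, \emph{there are at most $C$ possibilities for these linear systems}. In particular, for $c\in Y^k$ we can solve (\ref{E:system}) with $\sup|b'|\leq C\sup|c|$.

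For $c\in Z^k$ the cochain $q^*c$ is closed at scale $t/2$ and $(t/2)$-supported in $B(x,2\Lambda t)$. For $k=n$ put $\deg c:=\langle q^*c\rangle$. Lemma \ref{L:topology}(i), applied at scale $t/2$, shows that $Y^k=Z^k$ for $k<n$ and that $\ker\deg\subset Y^n$. Conversely, (\ref{E:system}) makes $q^*c$ a coboundary at scale $\varepsilon$. Thus $\ker\deg=Y^n$.

The functional $\deg$ takes integer values on the integer points of $Z^n$, and by Lemma \ref{L:topology}(ii) it takes the value $1$ there. A linear functional that maps the integer points onto $\mathbb Z$ is determined up to sign by its kernel. So there are at most $C$ possibilities for the pair $(Z^n,\deg)$. Consequently $|\deg c|\leq C\sup|c|$ on $Z^n$, and there is $c_0\in Z^n$ with $\deg c_0=1$ and $\sup|c_0|\leq C$.

A cochain $c$ as in (i) restricts to an element of $Z^n$ of degree $\langle c\rangle$, which proves (i). The cochain $Mc_0$ is closed at scale $t/2$, and $\langle Mc_0\rangle=1$ by (\ref{E:mollify}) applied to $q^*c_0$. This proves (ii).

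For (iii), solve (\ref{E:system}) with $\sup|b'|\leq C\sup|c|$. By (\ref{E:mollify}) we have $c=\delta(Mb'+Hc)$ at scale $\varepsilon$. In the sum defining $Hc$ keep only the terms with all $v_l\in B(x,(\Lambda+1)t)$. This does not change $Hc$ at scale $\varepsilon$, by the support property of $c$. At most $C$ terms remain, each in $\cC^{k-1}$ with norm at most $C\|c\|_t$. Let $b$ be the sum of these terms and $Mb'$.
\end{proof}

We also need covers of multiplicity $n+1$. Their existence is a case of the bound for the Nagata dimension in \cite{LR15}. We include a proof to keep track of the constant.

\begin{lemma}\label{L:cover}
There is $\eta=\eta(n,A)\in(0,1)$ such that for each $t$-net $N$ there is a map $p:X\to N$ with $d(x,p(x))\leq2t$ that takes at most $n+1$ values on each set of diameter at most $\eta t$.
\end{lemma}

\begin{proof}
Let $w_v$, $v\in N$, be independent and uniformly distributed in $[0,t]$. Let $p(x)$ be a minimizer of $v\mapsto d(x,v)+w_v$. Then $d(x,p(x))\leq2t$. For $u\in N$ choose an $\eta t$-dense subset of $B(u,t)$ with at most $C\eta^{-n}$ points. Let $E_u$ be the event that for one of these points $x'$ and some $n+2$ distinct $v\in N\cap B(u,4t)$, the numbers $d(x',v)+w_v$ lie in an interval of length $4\eta t$.

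The probability of $E_u$ is at most $C\eta^{-n}\eta^{n+1}=C\eta$, and $E_u$ is independent of the collection of all but $C$ of the other events. For small $\eta$, the Lov\'asz local lemma \cite[Chapter 5]{AS} gives weights for which no $E_u$ occurs. Now let $F$ have diameter at most $\eta t$. It meets some $B(u,t)$ and therefore lies within distance $2\eta t$ of one of the points $x'$. For $x\in F$ we have $p(x)\in B(u,4t)$, and $d(x',p(x))+w_{p(x)}$ exceeds the minimum at $x'$ by at most $4\eta t$. So $p(F)$ has at most $n+1$ elements.
\end{proof}

\section{Integration and the exterior derivative}\label{S:derivative}

We now pass from cochains to forms. Define $\pi:\cC^k\to\Omega^k$ by
\[\pi(f_0\otimes\dots\otimes f_k):=f_0\,\partial f_1\wedge\dots\wedge\partial f_k.\]
At a.e. $x$ the value $\pi c(x)$ is obtained from the function $c(x,\cdot,\dots,\cdot)$ by applying the linear map $f\mapsto\partial f(x)$ in each variable. This map depends only on the germ of $f$ at $x$. Hence $\pi$ is well defined, and $\pi c=0$ a.e. on an open set $U$ if $c$ vanishes on all sufficiently small tuples in $U$. Moreover,
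\begin{equation}\label{E:pi}
|\pi c|\leq Ct^{-k}\|c\|_t,\qquad \pi\delta(f_0\otimes\dots\otimes f_k)=\partial f_0\wedge\dots\wedge\partial f_k.
\end{equation}

\begin{proposition}\label{P:integral}
We have $\dim T_x^*X=n$ for a.e. $x$. There is a measurable section $\tau$ of $\Lambda^nT^*X$ with $C^{-1}\leq|\tau|\leq C$ such that the integral $\int\omega:=\int_X\langle\omega,\tau\rangle\,dm$ of $n$-forms has the following properties.
\begin{enumerate}
\item[(i)] $\int\pi\delta b=0$ for all $b\in\cC^{n-1}$.
\item[(ii)] $\int\pi c=\langle c\rangle$ if $c\in\cC^n$ is closed at some scale.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t$ be small and let $N$ and $p$ be as in Lemma \ref{L:cover}. If $a$ is an alternating $n$-cochain, then $p^*a$ is closed at scale $\eta t$, because $\delta a$ vanishes on tuples with a repeated entry. Put $[a]_t:=\langle p^*a\rangle$. This functional vanishes on coboundaries, and it equals $\langle a\rangle$ if $a$ is closed at scale $5t$.

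Expand $a|_{N^{n+1}}$ in terms of the alternating indicator functions of the subsets of $N$ with $n+1$ elements. Only subsets of diameter at most $5t$ contribute to $[a]_t$. The pullback of each such indicator is closed at scale $\eta t$ and $\eta t$-supported in a ball of radius $8t$. Lemma \ref{L:bounded}(i) and the volume bounds give
\begin{equation}\label{E:mass}
|[a]_t|\leq Ct^{-n}\int_X\sup_{\sigma\subset B(x,6t)}|a(\sigma)|\,m(dx).
\end{equation}

For a tuple $\sigma=(x_0,\dots,x_k)$ let $f^\sigma$ be the affine function on the standard simplex $\Sigma^k$ with vertex values $f(x_l)$. Define $I$ on $\cC^k$ by
\begin{align*}
I(f_0\otimes\dots\otimes f_k)(\sigma)&:=\int_{\Sigma^k}f_0^\sigma\,\mathrm df_1^\sigma\wedge\dots\wedge\mathrm df_k^\sigma\\
&=\frac1{(k+1)!}\Big(\sum_lf_0(x_l)\Big)\det\big(f_i(x_l)-f_i(x_0)\big)_{i,l=1}^k.
\end{align*}
The cochain $Ic$ is alternating, and $\delta I=I\delta$ by Stokes' theorem. The operator $I$ is dual to a chain map which fixes vertices and sends $\sigma$ to a linear combination of tuples with entries from $\sigma$. These tuples form an acyclic complex. By the acyclic carrier theorem, $c-Ic$ is therefore a coboundary at any scale at which $c$ is closed.

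Let $c\in\cC^n$. We claim that
\begin{equation}\label{E:pointwise}
\limsup_{t\to0}\ t^{-n}\sup_{\sigma\subset B(x,6t)}|Ic(\sigma)|\leq C|\pi c(x)|\quad\text{for a.e. }x.
\end{equation}
Insert (\ref{E:diff}) in the determinants. If $\dim T_x^*X<n$, the leading terms vanish. Otherwise, by (\ref{E:rank}), we can choose linear combinations $y_1,\dots,y_n$ of the chart functions whose differentials form an orthonormal basis at $x$. Write $\pi c(x)=\theta\,\partial y_1\wedge\dots\wedge\partial y_n$. Then
\[Ic(\sigma)=\frac\theta{n!}\det\big(y_i(x_l)-y_i(x_0)\big)+o(t^n),\]
and $\Lip y_i(x)\leq A$. This proves (\ref{E:pointwise}).

The expression under the $\limsup$ is bounded uniformly in $t$ and $x$. So by (\ref{E:mass}) we can define $T(c)$ as the limit of $[Ic]_{2^{-j}}$ along a fixed free ultrafilter, and Fatou's lemma gives $|T(c)|\leq C\int_X|\pi c|\,dm$. Hence $T(c)=\int_X\langle\pi c,\tau\rangle\,dm$ for a section $\tau$ with $|\tau|\leq C$. Properties (i) and (ii) follow from those of $I$ and $[\,\cdot\,]_t$.

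Finally, apply (ii) to the cochain of Lemma \ref{L:bounded}(ii). With (\ref{E:pi}) this gives
\[1\leq Ct^{-n}\int_{B(x,Ct)}|\tau|\,dm\]
for all $x$ and all small $t$. By Lebesgue's differentiation theorem $|\tau|\geq C^{-1}$ a.e. In particular $\Lambda^nT_x^*X\neq0$ a.e.
\end{proof}

It follows that the pairing $(\omega,\zeta)\mapsto\int\omega\wedge\zeta$ identifies $\cH_k$ with the dual of $\cH_{n-k}$, with equivalent norms.

\begin{theorem}\label{T:closable}
The formula $\partial(\pi c):=\pi\delta c$ defines a closable operator $\partial:\Omega^k\to\Omega^{k+1}$ with $\partial\partial=0$. For $\omega\in\Omega^k$ and $\zeta\in\Omega^{n-k-1}$ we have
\begin{equation}\label{E:ibp}
\int\partial\omega\wedge\zeta=(-1)^{k+1}\int\omega\wedge\partial\zeta.
\end{equation}
\end{theorem}

\begin{proof}
Let $c=f_0\otimes\dots\otimes f_k$ and $c'=g_0\otimes\dots\otimes g_{n-k-1}$. Apply Proposition \ref{P:integral}(i) to $f_0g_0\otimes f_1\otimes\dots\otimes f_k\otimes g_1\otimes\dots\otimes g_{n-k-1}$. By the Leibniz rule for $f_0g_0$,
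\[\int\pi\delta c\wedge\pi c'=(-1)^{k+1}\int\pi c\wedge\pi\delta c'.\]
By linearity this holds for all $c\in\cC^k$ and $c'\in\cC^{n-k-1}$. The pairing is nondegenerate and $\Omega^{n-k-1}$ is dense. So $\pi c=0$ implies $\pi\delta c=0$, and $\partial$ is well defined. The same identity gives (\ref{E:ibp}) and closability.
\end{proof}

\begin{definition}
A form $\omega\in\cH_k$ belongs to $\cD_k$ if there is a form $\partial\omega\in\cH_{k+1}$, its \emph{weak exterior derivative}, such that (\ref{E:ibp}) holds for all $\zeta\in\Omega^{n-k-1}$. We put $\cD_n:=\cH_n$. A form $\omega\in\cD_k$ is \emph{closed} if $\partial\omega=0$.
\end{definition}

The operator $(\partial,\cD_k)$ is closed and local, and $\partial\partial=0$. For Lipschitz $f$ and $\omega\in\cD_k$ we have $f\omega\in\cD_k$ and $\partial(f\omega)=\partial f\wedge\omega+f\,\partial\omega$. All of this is immediate from the definition.

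\section{Dual forms and regularization}\label{S:regularization}

The following parametrix is the source of all later results.

\begin{theorem}\label{T:parametrix}
There is $t_0=t_0(n,A)>0$, and for $j\geq0$ and $t_j:=2^{-j}t_0$ there are bounded operators $S_j:\cH_k\to\Omega^k\subset\cH_k$ and $G_j:\cH_k\to\cH_{k-1}$, with the following properties.
\begin{enumerate}
\item[(i)] $\|S_j\|\leq C$, $\operatorname{rank}S_j\leq Ct_j^{-n}$ and $\|G_j\|\leq Ct_j$. If $\omega=0$ on $B(x,r+Ct_j)$, then $G_j\omega=0$ on $B(x,r)$.
\item[(ii)] $S_j\omega\to\omega$ weakly for every $\omega\in\cH_k$.
\item[(iii)] For $\omega\in\cD_k$ we have $\partial S_j\omega=S_j\partial\omega$, $G_j\omega\in\cD_{k-1}$ and
\begin{equation}\label{E:homotopy}
\omega=S_j\omega+\partial G_j\omega+G_j\partial\omega.
\end{equation}
\end{enumerate}
\end{theorem}

The proof uses one simplicial complex for all scales. Choose $t_j$-nets $N_j$ with partitions of unity $(\varphi_v)_{v\in N_j}$, and regard the sets $N_j$ as disjoint. For $v\in N_j$ put $B_v:=B(v,4t_j)$. A \emph{$k$-simplex} is a tuple $\sigma=(v_0,\dots,v_k)$ with entries in $N_j\cup N_{j+1}$, for some $j$, such that $\bigcap_lB_{v_l}\neq\emptyset$. Its \emph{level} is the smallest $j$ for which it has an entry in $N_j$. Faces of simplices are simplices. The next lemma provides a substitute for the dual cells of a triangulation.

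\begin{lemma}\label{L:dual}
If $t_0=t_0(n,A)$ is small enough, there are forms $D_\sigma\in\Omega^{n-k}$, indexed by the $k$-simplices and equal to zero for $k>n$, such that:
\begin{enumerate}
\item[(i)] $\int D_v=1$ for every vertex $v$;
\item[(ii)] $\partial D_\sigma=\sum_l(-1)^lD_{\sigma^l}$ for $k\geq1$;
\item[(iii)] if $\sigma$ has level $j$, then $|D_\sigma|\leq Ct_j^{k-n}$, and $D_\sigma=0$ outside $B(v_0,Ct_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $k\leq n+1$ we find constants $\Lambda_k=\Lambda_k(n,A)$ and cochains $e_\sigma\in\cC^{n-k}$ such that, for $\sigma$ of level $j$:
\begin{itemize}
\item $\|e_\sigma\|_{t_j}\leq\Lambda_k$, and $e_\sigma$ is $(t_j/\Lambda_k)$-supported in $B(v_0,\Lambda_kt_j)$;
\item at scale $t_j/\Lambda_k$ we have $\delta e_\sigma=\sum_l(-1)^le_{\sigma^l}$ if $k\geq1$, and $\delta e_\sigma=0$ if $k=0$.
\end{itemize}
For a vertex $v$ take the cochain of Lemma \ref{L:bounded}(ii), so that $\langle e_v\rangle=1$.

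Let $k\geq1$ and $c:=\sum_l(-1)^le_{\sigma^l}$. The faces of $\sigma$ have level $j$ or $j+1$, and $\diam\sigma\leq8t_j$. Put $t:=t_j/(2\Lambda_{k-1})$. Then $c$ is $t$-supported in $B(v_0,(\Lambda_{k-1}+8)t_j)$ and $\|c\|_t\leq C$. Moreover $c$ is closed at scale $t$, since for $k\geq2$ the faces of faces cancel. If $k=1$, then $\langle c\rangle=1-1=0$. So Lemma \ref{L:bounded}(iii) provides $e_\sigma$. For $k=n+1$ it gives $c=0$ and $e_\sigma=0$.

The constants $\Lambda_k$ do not depend on $t_0$. We may therefore choose $t_0$ so small that all these applications of Lemma \ref{L:bounded} are permitted. Put $D_\sigma:=\pi e_\sigma$. The assertions follow from Proposition \ref{P:integral}(ii), the locality of $\pi$ and (\ref{E:pi}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:parametrix}]
For $\omega\in\cH_k$ and a $k$-simplex $\sigma$ of level $j$ put
\[R\omega(\sigma):=(-1)^{k(k+1)/2}\int\omega\wedge D_\sigma.\]
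Lemma \ref{L:dual} and (\ref{E:ibp}) give $R1=1$ and
\begin{equation}\label{E:R}
|R\omega(\sigma)|\leq Ct_j^{k-n}\int_{B(v_0,Ct_j)}|\omega|\,dm,\qquad \delta R\omega=R\partial\omega\quad(\omega\in\cD_k).
\end{equation}

Let $a$ be a function on the $k$-simplices, extended by zero to other tuples. Define the Whitney form
\[W_ja:=\sum_{v\in N_j^{k+1}}a(v)\,\varphi_{v_0}\,\partial\varphi_{v_1}\wedge\dots\wedge\partial\varphi_{v_k}\]
and the $(k-1)$-form
\begin{multline*}
P_ja:=\sum_{i=0}^{k-1}(-1)^i\sum a(v_0,\dots,v_i,w_i,\dots,w_{k-1})\\
\times\pi\big(\varphi_{v_0}\otimes\dots\otimes\varphi_{v_{i-1}}\otimes\varphi_{v_i}\varphi_{w_i}\otimes\varphi_{w_{i+1}}\otimes\dots\otimes\varphi_{w_{k-1}}\big),
\end{multline*}
where the inner sum is over all $v_l\in N_j$ and $w_l\in N_{j+1}$. In these sums the form attached to a tuple that is not a simplex vanishes, because the supports of the corresponding functions $\varphi$ have no common point. We have
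\begin{equation}\label{E:W}
\partial W_ja=W_j\delta a,\qquad W_{j+1}a-W_ja=\partial P_ja+P_j\delta a.
\end{equation}
The first identity follows from $\sum_v\varphi_v=1$. For the second, choose $v_l\in N_j$ and $w_l\in N_{j+1}$ in (\ref{E:prism}) independently with probabilities $\varphi_{v_l}(x_l)$ and $\varphi_{w_l}(x_l)$, take expectations and apply $\pi$.

Put $S_j:=W_jR$ and $K_j:=P_jR$. At each point at most $C$ terms of the sums are nonzero. By (\ref{E:R}),
\begin{equation}\label{E:kernel}
|S_j\omega(x)|+t_j^{-1}|K_j\omega(x)|\leq Ct_j^{-n}\int_{B(x,Ct_j)}|\omega|\,dm.
\end{equation}
The averaging operator on the right has norm at most $C$ on $L_2(X,m)$. Thus $G_j:=\sum_{i\geq j}K_i$ converges in norm, and (i) follows. By (\ref{E:R}) and (\ref{E:W}), for $\omega\in\cD_k$ and $J>j$,
\begin{equation}\label{E:telescope}
\partial S_j\omega=S_j\partial\omega,\qquad S_J\omega-S_j\omega=\partial\sum_{i=j}^{J-1}K_i\omega+\sum_{i=j}^{J-1}K_i\partial\omega.
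\end{equation}

To prove (ii), apply (\ref{E:kernel}) to $(f-f(x))\omega$ for a Lipschitz function $f$. This gives
\begin{equation}\label{E:commutator}
\|S_j(f\omega)-fS_j\omega\|\leq Ct_jL(f)\|\omega\|.
\end{equation}
As $S_j1=1$, we get $S_jf\to f$, and (ii) follows for $k=0$ by density. Suppose (ii) holds in degree $k-1$, and let $\xi\in\Omega^{k-1}$. The forms $S_j\partial\xi=\partial S_j\xi$ are bounded in $\cH_k$, and for $\zeta\in\Omega^{n-k}$,
\[\int\partial S_j\xi\wedge\zeta=(-1)^k\int S_j\xi\wedge\partial\zeta\longrightarrow(-1)^k\int\xi\wedge\partial\zeta=\int\partial\xi\wedge\zeta.\]
Hence $S_j\partial\xi\to\partial\xi$ weakly. By (\ref{E:commutator}) also $S_j(f\partial\xi)\to f\partial\xi$ weakly. The forms $f\partial\xi$ span $\Omega^k$, so (ii) holds in degree $k$.

Finally let $J\to\infty$ in (\ref{E:telescope}). Since the graph of $\partial$ is weakly closed, we obtain (iii).
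\end{proof}

\begin{corollary}\label{C:core}
The forms $S_j\omega$, $j\geq0$, $\omega\in\cD_k$, span a core for $(\partial,\cD_k)$. In particular $(\partial,\cD_k)$ is the closure of $(\partial,\Omega^k)$ and does not depend on $\tau$, and $\cD_0=\cF$.
\end{corollary}

\begin{proof}
The pairs $(S_j\omega,\partial S_j\omega)$ converge weakly to $(\omega,\partial\omega)$, and a linear subspace has the same weak and strong closures.
\end{proof}

\section{Locally exact forms and \v{C}ech cohomology}\label{S:cech}

In this section we identify the cohomology of the complex $(\cD_k,\partial)$. The following definition extends the notion of local exactness of \cite{HT15} to all degrees.

\begin{definition}
A form $\omega\in\cH_k$, $k\geq1$, is \emph{locally exact} if there are a finite open cover $\{U_\beta\}$ of $X$ and forms $\xi_\beta\in\cD_{k-1}$ with $\omega=\partial\xi_\beta$ a.e. on $U_\beta$.
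\end{definition}

\begin{theorem}\label{T:poincare}
Let $\omega\in\cD_k$ and $\partial\omega=0$ near $x$. If $k=0$, then $\omega$ is constant near $x$. If $k\geq1$, then $\omega=\partial\xi$ near $x$ for some $\xi\in\cD_{k-1}$. Consequently a form of positive degree is closed if and only if it is locally exact.
\end{theorem}

\begin{proof}
Choose $j$ so large that $\partial\omega=0$ on $B(x,Ct_j)$, with $C$ large. By (\ref{E:homotopy}) we have $\omega=S_j\omega+\partial G_j\omega$ on $B(x,t_j)$. On this ball only the vertices in $V:=N_j\cap B(x,3t_j)$ contribute to $S_j\omega$. Every tuple in $V$ is a simplex, and $\delta R\omega=0$ on these tuples by (\ref{E:R}).

If $k=0$, then $R\omega$ is constant on $V$, and so $\omega=S_j\omega$ is constant on $B(x,t_j)$. If $k\geq1$, fix $v_*\in V$ and put $b(\sigma):=R\omega(v_*,\sigma)$ for tuples in $V$ and $b:=0$ otherwise. Then $\delta b=R\omega$ on tuples in $V$. Hence $\omega=\partial(W_jb+G_j\omega)$ on $B(x,t_j)$.

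By compactness, closed forms are therefore locally exact. Conversely, let $\omega$ be locally exact, and let $(\psi_\beta)$ be a Lipschitz partition of unity subordinate to $\{U_\beta\}$. For $\zeta\in\Omega^{n-k-1}$ we have $\int\omega\wedge\partial\zeta=\sum_\beta\int\partial\xi_\beta\wedge\partial(\psi_\beta\zeta)=0$.
\end{proof}

\begin{theorem}\label{T:derham}
For every $k$ there is an isomorphism
\[\{\omega\in\cD_k:\partial\omega=0\}\big/\partial\cD_{k-1}\cong\check H^k(X;\R).\]
\end{theorem}

\begin{proof}
For $U\subset X$ open let $\cD_k(U)$ be the space of forms on $U$ that agree near each point with an element of $\cD_k$. Since $\partial$ is local, this is a complex of sheaves. The sheaves are fine, because Lipschitz partitions of unity act on them, and $\cD_k(X)=\cD_k$ for the same reason. By Theorem \ref{T:poincare} they resolve the constant sheaf $\R$. The cohomology of the global sections of a fine resolution of $\R$ is the \v{C}ech cohomology, see \cite[Chapter 5]{Wa83}.
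\end{proof}

\section{The Hodge Laplacian and its spectrum}\label{S:laplacian}

Let $\partial^*$ be the Hilbert space adjoint of $\partial$. As for any complex of closed densely defined operators \cite{BL92}, the quadratic form
\[Q(\omega):=\|\partial\omega\|^2+\|\partial^*\omega\|^2,\qquad\omega\in\cD_k\cap\dom\partial^*,\]
is closed and densely defined.

\begin{definition}
The self-adjoint operator $\Delta_k=\partial\partial^*+\partial^*\partial$ associated with $Q$ is the \emph{Hodge Laplacian} on $k$-forms. The elements of $\mathbb H^k:=\ker\Delta_k=\ker\partial\cap\ker\partial^*$ are the \emph{harmonic $k$-forms}.
\end{definition}

\begin{theorem}\label{T:hodge}
Every $\omega\in\partial\cD_{k-1}$ can be written as $\omega=\partial\xi$ with $\|\xi\|\leq C\|\omega\|$. The operators $\partial$ and $\partial^*$ have closed range, and
\[\cH_k=\im\partial\oplus\mathbb H^k\oplus\im\partial^*,\qquad\mathbb H^k\cong\check H^k(X;\R).\]
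\end{theorem}

\begin{proof}
Let $\omega=\partial\xi_0$. By (\ref{E:R}) the system $\delta b=R\omega$ on the simplices with entries in $N_0$ has the solution $R\xi_0$. Since $N_0$ has at most $C$ points, there are at most $C$ possibilities for the matrix of this system. So it has a solution with $\sup|b|\leq C\|\omega\|$. By (\ref{E:homotopy}) and (\ref{E:W}),
\[\omega=W_0\delta b+\partial G_0\omega=\partial(W_0b+G_0\omega),\]
which proves the first statement. It implies that $\partial$, and hence $\partial^*$, has closed range. Thus $\cH_k=\ker\partial\oplus\im\partial^*$ and $\ker\partial=\im\partial\oplus\mathbb H^k$. Now apply Theorem \ref{T:derham}.
\end{proof}

\begin{theorem}\label{T:spectrum}
For $0\leq k\leq n$ the operator $\Delta_k$ has discrete spectrum. Its positive eigenvalues $\mu_{k,1}\leq\mu_{k,2}\leq\cdots$, repeated according to multiplicity, satisfy
\[C^{-1}i^{2/n}\leq\mu_{k,i}\leq Ci^{2/n},\qquad i\geq1.\]
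\end{theorem}

\begin{proof}
Let $\omega$ be in the domain of $Q$ and orthogonal to $\mathbb H^k$. Write $\omega=\omega_1+\omega_2$ with $\omega_1\in\im\partial$ and $\omega_2\perp\ker\partial$. By Theorem \ref{T:hodge} we have $\|\omega_2\|\leq C\|\partial\omega\|$ and $\omega_1=\partial\xi$ with $\|\xi\|\leq C\|\omega_1\|$. Then $\|\omega_1\|^2=\langle\xi,\partial^*\omega\rangle$ gives $\|\omega_1\|\leq C\|\partial^*\omega\|$. So the positive spectrum is bounded below by $C^{-1}$.

For any $\omega$ in the domain of $Q$, formula (\ref{E:homotopy}) gives
\begin{equation}\label{E:norm}
\|\omega\|^2=\langle S_j\omega,\omega\rangle+\langle G_j\omega,\partial^*\omega\rangle+\langle G_j\partial\omega,\omega\rangle.
\end{equation}
Hence $\|\omega\|^2\leq Ct_j^2Q(\omega)$ on $\ker S_j$, which has codimension at most $Ct_j^{-n}$. By the min-max principle the spectrum is discrete, and at most $C(1+\mu)^{n/2}$ eigenvalues are less than or equal to $\mu$. Together with the gap, this is the lower bound.

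The space $(\ker\partial)^\perp$ is invariant under $\Delta_k$, and $\partial$ maps the eigenforms in it injectively to eigenforms of $\Delta_{k+1}$ with the same eigenvalues. For the upper bound it is therefore enough to consider $k<n$ and the restriction of $\Delta_k$ to $(\ker\partial)^\perp$.

Let $t$ be small and $x\in X$. By Lemma \ref{L:bounded}(ii) and Proposition \ref{P:integral}(ii) there are functions $f_0,\dots,f_n$, vanishing outside $B(x,Ct)$ and with $\sup|f_l|+tL(f_l)\leq C$, such that
\[\xi_x:=f_0\,\partial f_1\wedge\dots\wedge\partial f_k,\qquad\zeta_x:=\partial f_{k+1}\wedge\dots\wedge\partial f_n\]
satisfy $\int\xi_x\wedge\zeta_x\geq C^{-1}$. We have $\|\partial\xi_x\|\leq Ct^{n/2-k-1}$ and $\|\zeta_x\|\leq Ct^{k-n/2}$. Choose at least $C^{-1}t^{-n}$ points $x$ for which these balls are disjoint. For a coefficient vector $a$ with Euclidean norm $|a|$ put $\xi:=\sum a_x\xi_x$ and $\zeta:=\sum a_x\zeta_x$. Since $\zeta\in\partial\Omega^{n-k-1}$, every closed $k$-form $\gamma$ satisfies
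\[C^{-1}|a|^2\leq\int(\xi-\gamma)\wedge\zeta\leq C\|\xi-\gamma\|\,t^{k-n/2}|a|.\]
So the projection $\xi'$ of $\xi$ onto $(\ker\partial)^\perp$ has norm at least $C^{-1}t^{n/2-k}|a|$, and
\[Q(\xi')=\|\partial\xi\|^2\leq Ct^{-2}\|\xi'\|^2.\]
The min-max principle with $t=C^{-1}i^{-1/n}$ completes the proof.
\end{proof}

\section{The case of sectional curvature bounded below}\label{S:curvature}

On a closed Riemannian manifold with its volume and Dirichlet integral, $\Omega^k$ contains the smooth forms and is contained in the domain of the distributional exterior derivative. By Corollary \ref{C:core}, $\Delta_k$ is then the usual Hodge Laplacian.

Let $\mathcal M(n,v,D)$ be the class of closed connected Riemannian $n$-manifolds with $\sec\geq-1$, $\vol\geq v>0$ and $\diam\leq D$. Grove and Petersen \cite{GP88}, see also \cite{GPW}, proved that there are $r_0>0$ and $A_0$, depending only on $n,v,D$, such that in these manifolds every ball of radius $r\leq r_0$ is contractible in the concentric ball of radius $A_0r$. The Bishop--Gromov inequality gives uniform two-sided volume bounds. After a fixed rescaling, the oriented members of $\mathcal M(n,v,D)$ thus satisfy Assumptions \ref{A:space} and \ref{A:form} with $A=A(n,v,D)$. In this section $C$ depends on $n,v,D$.

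\begin{theorem}\label{T:lott}
For $M\in\mathcal M(n,v,D)$, $0\leq k\leq n$ and $i\geq1$ we have $\mu_{k,i}(M)\geq C^{-1}i^{2/n}$.
\end{theorem}

\begin{proof}
For orientable $M$ this is Theorem \ref{T:spectrum}. Otherwise the orientation cover belongs to $\mathcal M(n,v,4D)$, and the eigenforms of $M$ lift to it.
\end{proof}

Now let $M_i\in\mathcal M(n,v,D)$ be oriented and converge to $X$ in the Gromov--Hausdorff sense. We realize the convergence in a common compact metric space $Z$, and we use the following known facts.
\begin{enumerate}
\item[(F1)] The limit $X$ is an $n$-dimensional Alexandrov space. For large $i$ there are homeomorphisms $M_i\to X$ whose distortion tends to zero. This is Perelman's stability theorem \cite{Ka07}.
\item[(F2)] The Riemannian volumes converge weakly to the Hausdorff measure $m$ of $X$, and $X$ carries a Dirichlet form with $|\partial f|=\Lip f$, see \cite{BGP,CC00}.
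\item[(F3)] Let $z^i_a\in M_i$ converge to $z_a\in X$ for $a=1,\dots,p$. For continuous $\Phi$ on $Z\times\R^{p\times p}$, the integral over $M_i$ of $\Phi\big(x,(\langle\partial d(z_a^i,\cdot),\partial d(z_b^i,\cdot)\rangle(x))_{a,b}\big)$ converges to the corresponding integral over $X$, see \cite{Ho11,Ho15}.
\item[(F4)] For a.e. $x\in X$ and every $\varepsilon>0$ there are $r>0$ and $z_1,\dots,z_n\in X$ with the following property. If $x^i,z_a^i\in M_i$ converge to $x,z_a$, then for large $i$ the map $(d(z_a^i,\cdot))_{a=1}^n$ is a $(1+\varepsilon)$-bi-Lipschitz embedding of $B(x^i,r)$ into $\R^n$. These are the strainer coordinates of \cite[Sections 9 and 10]{BGP}.
\end{enumerate}
By (F1) and (F2), $X$ is an orientable manifold that inherits the contractibility and volume bounds, with somewhat worse constants. So the results of the previous sections apply to $X$.

\begin{theorem}\label{T:convergence}
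For all $k$ and $l$, the $l$-th eigenvalue of $\Delta_k$ on $M_i$ converges to the $l$-th eigenvalue of $\Delta_k$ on $X$. Here eigenvalues, including zero, are repeated according to multiplicity.
\end{theorem}

A \emph{test function} is a smooth function of the distances to finitely many points of $X$. A \emph{test form} $\zeta$ is a Lipschitz form built from test functions. Replacing the points by approximating points of $M_i$ gives a form $\zeta^i$ on $M_i$, with $\partial(\zeta^i)=(\partial\zeta)^i$. By (F3), $\langle\zeta^i,\xi^i\rangle\to\langle\zeta,\xi\rangle$ for any two test forms. In particular, the choices made change $\zeta^i$ only by $o(1)$ in norm. By (\ref{E:partition}) the forms $S_j\omega$ on $X$ are test forms. So, by Corollary \ref{C:core}, test forms are a core for $\partial$.

A bounded sequence of forms $\omega_i$ on $M_i$ converges \emph{weakly} to $\omega$ if $\langle\omega_i,\zeta^i\rangle\to\langle\omega,\zeta\rangle$ for all test forms $\zeta$. It converges \emph{strongly} if also $\|\omega_i\|\to\|\omega\|$. As in a fixed Hilbert space, bounded sequences have weakly convergent subsequences, norms are weakly lower semicontinuous, and the inner products of a weakly and a strongly convergent sequence converge. Every form on $X$ is a strong limit. See \cite[Section 2]{KS03}. The theorem follows from the next two lemmas.

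\begin{lemma}\label{L:weak}
Let $\omega_i\to\omega$ weakly.
\begin{enumerate}
\item[(i)] If $\partial^*\omega_i\to\xi$ weakly, then $\omega\in\dom\partial^*$ and $\partial^*\omega=\xi$.
\item[(ii)] If $\partial\omega_i\to\xi$ weakly, then $\omega\in\dom\partial$ and $\partial\omega=\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), pass to the limit in $\langle\partial^*\omega_i,\zeta^i\rangle=\langle\omega_i,\partial\zeta^i\rangle$ and use that test forms are a core.

For (ii) we may assume that the volume forms $o_i$ of $M_i$ converge weakly to an $n$-form $o$. Then $\|o\|^2\leq m(X)$. In the situation of (F4), the Jacobian of the embedding has one sign a.e. on the connected set $B(x^i,r)$, and its modulus is at least $(1+\varepsilon)^{-n}$. Pair $o_i$ with the transplant of $f\,\partial d(z_1,\cdot)\wedge\dots\wedge\partial d(z_n,\cdot)$, where $f\geq0$ is a test function supported in $B(x,r/2)$. Since distance functions have differentials of length at most one, we get in the limit
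\[\int_Xf|o|\,dm\geq(1+\varepsilon)^{-n}\int_Xf\,dm.\]
It follows that $|o|\geq1$ a.e., and therefore $|o|=1$ a.e.

Write $o=\theta\tau$ with a bounded function $\theta$. By Stokes' theorem on $M_i$ we have $\int\theta\,\partial\zeta=\langle\partial\zeta,o\rangle=0$ for all test forms $\zeta$ of degree $n-1$, and hence for all $\zeta\in\Omega^{n-1}$. Thus $\theta$ is a closed $0$-form. By Theorem \ref{T:poincare} it is a nonzero constant.

Let $*$ be the Hodge star on $X$ defined by the unit form $o$. For a test form $\zeta$, the forms $*\zeta^i$ converge weakly to $*\zeta$, because the wedge product of two test forms is a test form. They converge strongly because $*$ is isometric. We can therefore pass to the limit in
\[\int_{M_i}\partial\omega_i\wedge\zeta^i=(-1)^{k+1}\int_{M_i}\omega_i\wedge\partial\zeta^i,\]
where $k$ is the degree of $\omega_i$. After division by $\theta$ we obtain (\ref{E:ibp}), with $\xi$ in place of $\partial\omega$, for all test forms $\zeta$. By the core property it holds for all Lipschitz forms $\zeta$.
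\end{proof}

\begin{lemma}\label{L:compact}
If $\omega_i\to\omega$ weakly and $Q(\omega_i)$ is bounded, then $\omega_i\to\omega$ strongly and $Q(\omega)\leq\liminf_iQ(\omega_i)$.
\end{lemma}

\begin{proof}
The inequality follows from Lemma \ref{L:weak}. Pass to a subsequence along which $\|\omega_i\|$ tends to its upper limit, and fix $j$. Theorem \ref{T:parametrix} on $M_i$ gives
\[\omega_i=S_j\omega_i+\partial\kappa_i+\kappa_i',\qquad\|\kappa_i\|+\|\kappa_i'\|=O(t_j),\]
uniformly in $i$ and $j$. The form $S_j\omega_i$ is a Whitney form on a net of bounded cardinality, with bounded coefficients. Along a further subsequence the nets and the coefficients converge. By (\ref{E:partition}) and (F3), $S_j\omega_i$ then converges strongly to a test form $\zeta$.

We may also assume that $\kappa_i\to\kappa$ and $\kappa_i'\to\kappa'$ weakly. By Lemma \ref{L:weak}(ii), $\omega=\zeta+\partial\kappa+\kappa'$. Taking inner products as in (\ref{E:norm}), we find
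\[\lim_i\|\omega_i\|^2=\langle\zeta,\omega\rangle+O(t_j),\qquad\|\omega\|^2=\langle\zeta,\omega\rangle+O(t_j).\]
Now let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:convergence}]
Let $\nu_l(M_i)$ and $\nu_l(X)$ denote the eigenvalues in question. If $\nu_l(M_i)$ is bounded along a subsequence, then by Lemma \ref{L:compact} the first $l$ orthonormal eigenforms converge strongly along a further subsequence. Their limits are orthonormal, and the min-max principle gives $\nu_l(X)\leq\liminf_i\nu_l(M_i)$.

For the converse consider the operator $E:=1+\partial-\partial^*$ on forms of mixed degree. On $X$ and on $M_i$ it satisfies
\[\|E\omega\|^2=\|\omega\|^2+Q(\omega).\]
On $M_i$ it is invertible, because $\partial-\partial^*$ is skew-adjoint. Let $\omega$ be a $k$-form on $X$ in the domain of $Q$. Choose $g_i\to E\omega$ strongly and put $\omega_i:=E^{-1}g_i$. The forms $\omega_i$, $\partial\omega_i$ and $\partial^*\omega_i$ are bounded. By Lemma \ref{L:weak} and the injectivity of $E$ on $X$, they converge weakly to $\omega$, $\partial\omega$ and $\partial^*\omega$. The sum of their squared norms is $\|g_i\|^2$, which tends to $\|\omega\|^2+Q(\omega)$. So all three converge strongly, and the same is true after replacing $\omega_i$ by its component of degree $k$.

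Apply this to the first $l$ orthonormal eigenforms on $X$. The Gram matrices of the approximating forms converge, both for the inner product and for $Q$. The min-max principle gives $\limsup_i\nu_l(M_i)\leq\nu_l(X)$.
\end{proof}

\end{document}
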